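\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,a4}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bx}{{\bf x}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Qq}{{\mathcal Q}}
\newcommand{\LL}{{\mathsf L}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Li}{{\rm Li}_2}
\newcommand{\DD}{{\rm D}_2}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\zh}{z_{\rm hyp}}
\newcommand{\Dim}{{\it Proof.\ }}
\newcommand{\cvd}{\hfill$\Box$\medskip}

\title[The volume conjecture for quantum hyperbolic invariants]{The volume conjecture for quantum hyperbolic invariants of stably triangulated cusped manifolds}
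\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the quantum hyperbolic invariants (QHI) of a one-cusped hyperbolic $3$-manifold $M$ grow at the rate given by its volume. We assume that $M$ has a geometric ideal triangulation on which volume rigidity survives small errors in the gluing equations. If $M$ contains no closed surface of odd Euler characteristic, the volume conjecture holds for exactly one of two parity classes of weights. If $M$ contains such a surface, the conjecture fails for every weight. We verify the assumption for all but finitely many one-cusped manifolds of volume less than $3.66\ldots$, and for all manifolds tiled by regular ideal tetrahedra or octahedra. The proof uses Morse theory on a branched space carrying all the Poisson modes of the state sum at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

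In \cite{BB1,BB2} Baseilhac and Benedetti constructed the {\it quantum hyperbolic invariants} (QHI) $\Hh_N$ of a one-cusped hyperbolic $3$-manifold $M$. They are state sums of cyclic quantum dilogarithms, indexed by the odd integers $N\geq 3$ and defined up to roots of unity. They depend on a $PSL(2,\C)$-character $\rho$ and on cohomological data called {\it weights}. The volume conjecture for the QHI predicts that
\begin{equation}\label{VC}
\lim_{N\to\infty}\frac{2\pi}{N}\log|\Hh_N| = \Vol(M).
\end{equation}
The numerical experiments of \cite{BB2} indicated that \eqref{VC} holds for some weights only, and that paper asks for the growth rate as a function of the data. The answer has been obtained for the figure-eight knot complement \cite{BBA}. The present paper contains three advances.
\smallskip

{\bf From asymptotics to gluing equations:} On any ideal triangulation, we bound the growth rate by the volumes of approximate solutions of Thurston's equations. This reduces \eqref{VC} to a condition which does not involve $N$, and which we call {\it stability}.
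\smallskip

{\bf The exact range of the conjecture:} For every manifold with a stable triangulation we decide for which weights \eqref{VC} holds. Besides a parity condition on the longitude, we find a topological obstruction which no choice of weights removes.
\smallskip

{\bf Infinite families:} We prove stability for almost all manifolds of small volume, and for families of unbounded volume.
\smallskip

We do not prove that every cusped manifold has a stable triangulation, so the problem remains open in full generality.

\subsection{Stable triangulations and the main theorem}
Unless stated otherwise, a {\it cusped manifold} $M$ is oriented, complete hyperbolic of finite volume, with one cusp. It is the interior of a compact manifold $V$.

Let $T$ be an ideal triangulation of $M$ with $n$ tetrahedra, and put $\C_*=\C\setminus\{0,1\}$. A point $z\in\C_*^n$ gives the three pairs of opposite edges of the $j$-th tetrahedron the {\it shapes} $z^j_0$, $z^j_1=1/(1-z^j_0)$ and $z^j_2=1-1/z^j_0$. Let $W_e(z)$ be the product of the shapes around the edge $e$. Put $\Vol(z)=\sum_j\DD(z^j_0)$, where $\DD$ is the Bloch--Wigner dilogarithm. The gluing variety $G(T)$ is defined by the equations $W_e=1$. The triangulation is {\it geometric} if the complete structure is given by a point $\zh\in G(T)$ with all shapes in the upper half plane. {\it Volume rigidity} \cite{Fr} says that $\Vol(z)\leq\Vol(M)$ on $G(T)$, with equality only at the complete structure.

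\begin{defi}{\rm An {\it almost solution} is a sequence in $\C_*^n$ along which every $W_e$ tends to $1$. It {\it degenerates} if it leaves every compact subset of $\C_*^n$. Let $\Vol_\infty(T)$ be the supremum of the limits of $\Vol$ along degenerating almost solutions. We call $T$ {\it stable} if it is geometric and $\Vol_\infty(T)<\Vol(M)$.}
\end{defi}

By a diagonal argument the supremum is attained, if there is any degenerating almost solution.

A geometric triangulation $T$ computes the QHI on a set $\Omega$ of augmented characters. This set is the complement of finitely many points in the geometric component $X_0(M)$, and it contains the hyperbolic holonomy. (Apply \cite[Section 4.3]{BB2} to the Epstein--Penner components together with the component of $\zh$ in $G(T)$.) The boundary weights $k_f$ and $k_c$ combine into the {\it reduced weight} $\kappa=k_f-\pi i k_c\in H^1(\partial V;\C)$.

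Let $\lambda_0\in H_1(\partial V;\Z)$ be a primitive class of finite order $d_M$ in $H_1(V;\Z)$. Let $\lambda_M$ be the first of $\lambda_0$, $2\lambda_0$ that vanishes in $H_1(V;\Z/2)$. For a knot in $S^3$ we have $d_M=1$, and $\lambda_M$ is the longitude.

\begin{teo}\label{main}
Let $M$ be a cusped manifold with a stable triangulation. Fix $\rho\in\Omega$ and weights relative to $\rho$, and let $N\to\infty$ through the odd integers prime to $d_M$.
\smallskip

(1) Suppose that $M$ contains no closed embedded surface of odd Euler characteristic. As the weights vary, $\kappa(\lambda_M)$ takes two values modulo $4\pi i$. For one of them there is a constant $C$ such that, for large $N$,
$$N^{-C}e^{N\Vol(M)/2\pi}\leq|\Hh_N|\leq N^{C}e^{N\Vol(M)/2\pi},$$
so that \eqref{VC} holds. For the other one, $\limsup\frac{2\pi}{N}\log|\Hh_N|<\Vol(M)$.
\smallskip

(2) If $M$ contains such a surface, then $\limsup\frac{2\pi}{N}\log|\Hh_N|<\Vol(M)$ for all weights.
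\end{teo}

\subsection{Manifolds with a stable triangulation}
Denote by $v_3=1.01\ldots$ and $v_8=3.66\ldots$ the volumes of the regular ideal tetrahedron and octahedron.

\begin{teo}\label{families}
A cusped manifold $M$ has a stable triangulation in each of the following cases.
\begin{enumerate}
\item $M$ has a geometric triangulation with $n$ tetrahedra and $\Vol(M)>(n-1)v_3$. This includes the manifolds tiled by regular ideal tetrahedra.
\item $M$ is tiled by regular ideal octahedra.
\item $M$ is a Dehn filling of one cusp of the Whitehead link complement, or of the $(-2,3,8)$-pretzel link complement, along a slope outside a finite set.
\end{enumerate}
Consequently, Theorem \ref{main} applies to all but finitely many cusped manifolds of volume less than $v_8$.
\end{teo}

\begin{cor}\label{examples}
(1) The volume conjecture \eqref{VC} holds, for every $\rho\in\Omega$ and one parity class of weights, for the knot $5_2$, for the figure-eight sister, and for all but finitely many twist knots.

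(2) For all but finitely many $p/q$ with $p\equiv2$ mod $4$, it fails on the $p/q$-filling of one cusp of the Whitehead link complement, for every $\rho\in\Omega$ and all weights.
\end{cor}

{\bf Comments:}

{\bf a)} For the figure-eight knot, \cite{BBA} shows that the good value of $\kappa(\lambda_M)$ at the hyperbolic holonomy is $2\pi i$. It also shows that the other value gives growth rate exactly $0$, which is more precise than our inequality.

{\bf b)} Every cusped manifold has a geometric triangulation \cite{Ge}. Degenerating sequences of {\it exact} solutions have volumes bounded away from $\Vol(M)$ as soon as their characters diverge \cite{FS}. Stability asks for such a gap along almost solutions, which need not come from representations. We do not expect it to hold for all geometric triangulations.

{\bf c)} In Theorem \ref{families} (3) the number of tetrahedra is unbounded while the volume is bounded. So the termwise bound $|\Hh_N|\leq N^Ce^{Nnv_3/2\pi}$ is arbitrarily far from the truth, and the theorem accounts for massive cancellations.

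\subsection{Relation with earlier work}
The parity phenomenon was observed in \cite{BB2} and proved for the figure-eight knot in \cite{BBA}, where the state sum splits into one-dimensional sums. The same knot is treated in \cite{BWY,PW} for the related invariants of Bonahon--Wong--Yang. The Gaussian form of the state sums in Section \ref{gauss} is modelled on the $1$-loop invariants of \cite{DG,GY}, and its proof uses Kashaev's coordinates on triangles \cite{Ka}.

Poisson summation is used as in Ohtsuki's work \cite{Oh}, but we do not estimate the modes one by one. We glue them into a single cycle and deform it by Morse theory. Counting the contribution of a critical point by an intersection number is the principle of Picard--Lefschetz theory (see \cite{Wi}). The plane we intersect with, and the convexity of the potential on it, come from the work on the Andersen--Kashaev conjecture in \cite{BGP,BW}.

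The triangulations of Dehn fillings in Section \ref{stable} are those of \cite{GS,HMP,HMPT}. For the Chen--Yang conjecture, long Dehn fillings are treated in \cite{Sh}.

\subsection{Plan of the paper}
In Section \ref{gauss} we write the QHI as Gaussian sums, and we identify the parity condition. In Section \ref{integral} we turn these sums into integrals over a cycle. In Section \ref{morse} we deform the cycle and prove Theorem \ref{main}. In Section \ref{stable} we prove Theorem \ref{families} and Corollary \ref{examples}.
\smallskip

{\bf Notations.} We put $\zeta=e^{2\pi i/N}$. Halves in exponents of $\zeta$ are taken modulo $N$, so $\zeta^{1/2}=-e^{\pi i/N}$. The function $\log$ has imaginary part in $(-\pi,\pi]$. We write $a_N\asymp b_N$ if $N^{-C}|b_N|\leq|a_N|\leq N^C|b_N|$ for some $C$ and all large $N$. From now on $N$ is odd and prime to $d_M$.

\section{State sums as Gaussian sums}\label{gauss}

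\subsection{The quantum dilogarithm}
For $-\pi/N<\im u<2\pi+\pi/N$ put
$$\Phi_N(u)=\exp\int_{\R+i0}\frac{e^{-i(u-\pi i)t/\pi}}{4t\,\sinh t\,\sinh(t/N)}\,dt .$$
This is Faddeev's function $\Phi_{\mathsf b}((u-\pi i)/2\pi\mathsf b)$ with $\mathsf b^2=1/N$. It extends meromorphically and satisfies (see \cite{AK})
\begin{equation}\label{funct}
\Phi_N\Big(u-\frac{\pi i}N\Big)=(1-e^u)\,\Phi_N\Big(u+\frac{\pi i}N\Big),\qquad \Phi_N(u)=(1+e^{Nu})\,\Phi_N(u+2\pi i).
\end{equation}

\begin{lem}\label{estimate}
Let $|\im\alpha|<\pi$. On the closed strip $0\leq\im u\leq2\pi$ we have
$$\Phi_N(u+\alpha/N)=\exp\Big(\frac N{2\pi i}\Li(e^u)+r_N(u)\Big),\qquad r_N(u)=O(\log N+|u|),$$
locally uniformly in $\alpha$. On the open strip, $r_N$ converges locally uniformly.
\end{lem}

\Dim Replacing $1/\sinh(t/N)$ by $N/t$ in the integral gives $\frac N{2\pi i}\Li(e^u)$, by residues. Hence
$$r_N(u)=\int\frac{e^{-i(u-\pi i)t/\pi}}{4t\sinh t}\Big(\frac{e^{-i\alpha t/\pi N}}{\sinh(t/N)}-\frac Nt\Big)dt .$$
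Let the contour follow $\R$ and avoid $0$ by a half circle of radius $1/(1+|u|)$. The bracket is $O(1)$ for $|t|\leq N$, it is $O(N/|t|)$ for $|t|\geq N$, and it converges pointwise. The first factor is $O(|t|^{-2})$ for $|t|\leq1$ and $O(1/|t|)$ for $|t|\geq1$. On the open strip it decays exponentially. \cvd

\subsection{The state sums}
We recall the formulas of \cite[Sections 2, 3 and 9.1]{BB2}. Let $T$ be an ideal triangulation of $M$. Choose a weak branching in which all tetrahedra are positive; this is always possible. Each tetrahedron has ordered vertices and faces $F_0,\ldots,F_3$, where $F_0$, $F_2$ are outgoing and $F_1$, $F_3$ are ingoing. The edges $[01]$, $[12]$, $[02]$ and their opposites are labelled $0$, $1$, $2$ respectively.

The character is given by a point $w\in G(T)$. The weights are given by a flattening $f$ and a charge $c$, whose difference is the system of integer {\it colors} $d=f-c$. In each tetrahedron and around each edge,
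\begin{equation}\label{colors}
\sum_{k=0}^2(\log w_k+\pi id_k)=-\pi i,\qquad \sum_{E\to e}(\log w(E)+\pi id(E))=-2\pi i .
\end{equation}
Exponentiating, we see that the colors have an even sum in both cases. The value of $\kappa$ on a normal curve of $\partial V$ is the signed sum of $\log w+\pi id$ over the corners it cuts. Put $\bw_k=e^{\log w_k/N}\zeta^{d_k/2}$, so that $\bw_0\bw_1\bw_2=e^{-\pi i/N}$. For $u^N+v^N=1$ the function $\omega(u,v|x)=\prod_{r=1}^xv/(1-u\zeta^r)$ is $N$-periodic in $x$.

Up to a factor of modulus one, $\Hh_N$ is the contraction of the following tensors. A tetrahedron, with the index $t_r\in\Z/N$ on $F_r$, contributes
$$(\bw_0^{-c_1}\bw_1^{c_0})^{\frac{N-1}2}\,h(\bw_0)\ \zeta^{t_0t_3+t_3^2/2}\ \omega(\bw_0,\bw_1^{-1}|\,t_2-t_3)\ \delta_N(t_0+t_2-t_1),$$
where $h(u)=g(u)/g(1)$ and $g(u)=\prod_{r=1}^{N-1}(1-u\zeta^{-r})^{r/N}$. A face glued by the vertex permutation $(012)^r$ contributes $\Qq^r$. The matrix $\Qq$ has entry $N^{-1/2}\zeta^{-tt'-t'^2/2}$ for input $t$ and output $t'$.\footnote{This is the value of the product which defines $\Qq_N$ in \cite[Section 3.2]{BB2}. The closed formula displayed there has the two indices interchanged.}

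We have $\bw_0=\pm e^{O(1/N)}$ and $\bw_0^N=w_0\neq1$. Up to $O(\log N)$, $\log|g(\bw_0)|$ is therefore $N\int_0^1t\log|1\mp e^{2\pi it}|dt=0$. Also $|g(1)|=\sqrt N$. So the scalar factors above are $\asymp1$. By \eqref{funct},
\begin{equation}\label{omegaPhi}
\omega(e^{\alpha/N},e^{-\alpha'/N}|x)={\rm const}\cdot e^{-\alpha'x/N}\,\Phi_N\Big(\frac{\alpha+2\pi ix+\pi i}N\Big).
\end{equation}
Since $\DD(\pm1)=0$, Lemma \ref{estimate} gives, uniformly in $x$,
\begin{equation}\label{size}
\omega(\bw_0,\bw_1^{-1}|x)\asymp\exp\Big(\frac N{2\pi}\DD\big((-1)^{d_0}\zeta^x\big)\Big).
\end{equation}

\subsection{A Lagrangian lattice}
Let $J=\bigoplus_j\Z^3/\Z(1,1,1)$ be Neumann's symplectic lattice, generated by the pairs of opposite edges. We regard its elements as linear forms $b\cdot x+a\cdot y$ with $a,b\in\Z^n$: the pairs $0,1,2$ of the $j$-th tetrahedron are $x_j$, $y_j$, $-x_j-y_j$. An edge $e$ defines $\beta(e)\in J$, the sum of the abstract edges around it. A normal curve $C\subset\partial V$ defines $\delta(C)\in J$, the signed sum of the corners it cuts.

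Let $E$ be the span of the $\beta(e)$, and $\bar E=J\cap\mathbb QE$. We use the following results of Neumann \cite{Ne}, recalled in \cite[Section 4.3]{BB2}. One has $E\subset E^\perp$, and $\delta$ takes values in $E^\perp$. There is a homomorphism $\gamma:E^\perp\to H_1(\partial V;\Z)$ with $\gamma\delta=2$. Its kernel is $\bar E$, and its image consists of the classes which vanish in $H_1(V;\Z/2)$. Finally $2\bar E\subset E$.

Choose $\xi_M\in E^\perp$ with $\gamma(\xi_M)=\lambda_M$, and put
$$\LL=\gamma^{-1}(\Z\lambda_0)=\bar E\oplus\Z\xi_M .$$
This is a primitive Lagrangian sublattice of $J$. The span of $E$ and $\delta(d_M\lambda_0)$ has finite index in $\LL$, and this index divides a power of $2d_M$.

\begin{prop}\label{kernel}
We have
\begin{equation}\label{gsum}
\Hh_N\asymp\sum_{x\in(\Z/N)^n}K(x)\prod_j\omega\big(\bw^j_0,1/\bw^j_1|x_j\big),
\end{equation}
where $\max|K|\asymp1$ and, for every $b\cdot x+a\cdot y\in\LL$,
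\begin{equation}\label{quasi}
K(x+a)=\zeta^{\,b\cdot x+a\cdot b/2}K(x).
\end{equation}
The same holds, with another $K$, after permuting cyclically the labels $0,1,2$ in any tetrahedra.
\end{prop}

\Dim Let $\Xi$ be the $\Z/N$-module of the states allowed by the Kronecker symbols. Let $\bx:\Xi\to(\Z/N)^n$ record $t_2-t_3$ in each tetrahedron. Then \eqref{gsum} holds with $K(x)=\sum_{\bx(\bt)=x}\zeta^{Q(\bt)}$, for a homogeneous quadratic form $Q$. As $N$ is odd, the Gauss sum $\sum_xK(x)$ has modulus at least $1$. Hence $\max|K|\asymp1$.

Let $B$ be the bilinear form with $B(\bt,\bt)=2Q(\bt)$. Let $\Lambda$ be the set of pairs $(\bx(\bt),y)$ such that $B(\bt,\cdot)+y\cdot\bx=0$. Suppose that $b\cdot x+a\cdot y$ vanishes on $\Lambda$. Then $(b\cdot\bx,a)$ annihilates the kernel of the transpose of the map $\bt\mapsto(B(\bt,\cdot),\bx(\bt))$. By duality it is the image of some $\bt$. Translating the summation variable by $\bt$ gives \eqref{quasi}. As $N$ is prime to $2d_M$, it now suffices to show that the forms $\beta(e)$ and $\delta(d_M\lambda_0)$ vanish on $\Lambda$.

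At a point of $\Lambda$, the phase $Q+y\cdot\bx$ is stationary. Use one Lagrange multiplier for each Kronecker symbol. Then each index $t$ acquires a {\it momentum} $p$. It is the derivative of the phase of the tensor which $t$ leaves, and also minus the derivative of the phase of the tensor which $t$ enters. In a tetrahedron we get
$$t_1=t_0+t_2,\quad x=t_2-t_3,\quad p_0=p_1+t_3,\quad p_2=p_1+y,\quad p_3=y-t_0-t_3 .$$
Across $\Qq$ we get $(t',p')=(p,-t-p)$.

On a face $F$ with data $(t,p)$, let $\phi_F$ take the values $t$, $-t-p$, $p$ on the edges $[01]$, $[12]$, $[02]$ of $F$. These values sum to zero. The rule for $\Qq$ says precisely that $\phi_F$ is preserved by the gluing $(012)$, so $\phi_F$ is the same on both sides of each face of $T$. Let $\epsilon_F=1$ if $F$ is outgoing and $\epsilon_F=-1$ otherwise. For the common edge $E$ of two faces $F,F'$ of a tetrahedron, consider $\epsilon_F\phi_F(E)+\epsilon_{F'}\phi_{F'}(E)$. Its six values are
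$$\begin{array}{ll}
[01]:\ t_2-t_3=x, & [23]:\ t_1+p_1-t_0-p_0=x,\\
{}[12]:\ t_0+t_3+p_3=y, & [03]:\ p_2-p_1=y,\\
{}[02]:\ -t_1-p_3=-x-y,\qquad & [13]:\ p_0-t_2-p_2=-x-y .
\end{array}$$
Around an edge $e$ of $T$ the terms cancel in pairs, so $\beta(e)$ vanishes on $\Lambda$.

Now truncate the tetrahedra. Orient the sides of the triangle at a vertex $v$ as its boundary. Give the side lying in $F$ the value of $\epsilon_F\phi_F$ on the edge of $F$ opposite to $v$, and give the long edges the value $0$. The values sum to zero on hexagons, and by the table also on triangles. So they define a cocycle $\mathfrak a$ on $V$.

Let a normal curve $C$ cross sides numbered $k=1,2,\ldots$. Let $L_k$, $R_k$ be the values of $\epsilon_F\phi_F$ at the left and right ends of the $k$-th side, computed in the triangle that $C$ enters. A triangle in which $C$ cuts the left corner contributes $L_k-L_{k+1}$ to $\delta(C)$. One in which it cuts the right corner contributes $R_{k+1}-R_k$. Subtract $\sum_k(L_k-L_{k+1})=0$. We are left with the sum of $(L_{k+1}+R_{k+1})-(L_k+R_k)$ over the right corners. Up to a common sign, these terms are the values of $\mathfrak a$ on the sides not crossed by $C$, and those sides form a path homotopic to $C$. Thus $\delta(C)=\pm\mathfrak a(C)$, which vanishes for $C=d_M\lambda_0$.

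For the last claim, let $\hat\omega(y)=\sum_x\zeta^{-xy}\omega(\bw_0,\bw_1^{-1}|x)$. The recursion for $\omega$ gives
$$\frac{\hat\omega(y)}{\hat\omega(y-1)}=\frac{\bw_0}{1-\bw_1^{-1}\zeta^{-y}}=\zeta^{y-1/2}\frac{\bw_2^{-1}}{1-\bw_1\zeta^y}.$$
So $\hat\omega(y)$ is a multiple of $\zeta^{y^2/2}\omega(\bw_1,\bw_2^{-1}|y)$. The factor is $\asymp1$, by Parseval's identity and \eqref{size}. By Fourier inversion we get a sum of the same kind as before, with $x_jy_j+y_j^2/2$ added to $Q$. In its set $\Lambda$, the pair $(x_j,y_j)$ is replaced by $(y_j,-x_j-y_j)$, as required. \cvd

\subsection{The parity condition}
For $\bn\in\Z^{3n}$ put $z^\bn=\prod(z^j_k)^{n^j_k}$ and $q(\bn)=\sum_j(n^j_0n^j_1+n^j_1n^j_2+n^j_2n^j_0)$. The {\it twisted gluing equations} are
\begin{equation}\label{twisted}
z^\bn=(-1)^{\bn\cdot d+q(\bn)}\qquad\text{for all $\bn$ representing an element of $\LL$.}
\end{equation}
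They are invariant under cyclic permutations of the labels, and each one depends only on the class of $\bn$ in $J$. For $b\cdot x+a\cdot y$ the equation reads $z_0^bz_1^a=(-1)^{a\cdot b+b\cdot d_0+a\cdot d_1}$. As $\LL$ is isotropic, both sides are multiplicative on $\LL$.

\begin{lem}\label{parity}
(1) The equation for $\beta(e)$ is $W_e(z)=1$.

\noindent Assume further that $T$ is geometric, and that $w$ lies in the component of $\zh$ in $G(T)$.

(2) The point $\zh$ satisfies the equations for $\bar E$ if and only if $M$ contains no closed embedded surface of odd Euler characteristic.

(3) As the weights vary, $\kappa(\lambda_M)$ takes two values modulo $4\pi i$, and $\zh$ satisfies the equation for $\xi_M$ for exactly one of them.
\end{lem}

\Dim (1) Here $\bn\cdot d$ is even. The number $q(\bn)$ counts the pairs of abstract edges around $e$ which lie in a common face of a tetrahedron. Each face of $T$ is counted from both sides, so $q(\bn)$ is even too.

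(2) Modulo $E$, an element of $\bar E$ has the form $\frac12\sum a_e\beta(e)$ with $a_e\in\{0,1\}$. Its integrality means that, in each tetrahedron, the sums of $a$ over the four faces have the same parity. This parity is then constant on $T$. As $\sum_e\beta(e)=0$, we may replace $a$ by $1-a$ and assume that $a$ is a cocycle mod $2$. These cocycles represent $H^1(V,\partial V;\Z/2)\cong H_2(V;\Z/2)$. Each one is dual to a closed normal surface $S$ which meets the edge $e$ in $a_e$ points. Say $S$ has $n_v$ vertices, $n_t$ triangles and $n_q$ quadrilaterals, so that $\chi(S)=n_v-n_t/2-n_q$.

Let $\bn$ have an entry $1$ at the pair of edges missed by each quadrilateral, and $0$ elsewhere. Then $q(\bn)=0$, and $\bn$ represents $-\frac12\sum a_e\beta(e)$. Consider a labelling $\vartheta$ with sum $1$ in each tetrahedron and sum $2$ around each edge. Summing it around the edges met by $S$ gives $2n_v=n_t+2n_q-2\bn\cdot\vartheta$, that is, $\bn\cdot\vartheta=-\chi(S)$. Apply this to $\log\zh/\pi i$ and, by \eqref{colors}, to $-(\log w+\pi id)/\pi i$. We get
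$$\zh^\bn=(-1)^{\chi(S)}=(-1)^{\bn\cdot d}w^\bn .$$
The function $z^\bn$ has square $1$ on $G(T)$, so $w^\bn=\zh^\bn$ by connectedness. Hence $\bn\cdot d$ is even, and $\zh$ satisfies the equation for $\bn$ exactly when $\chi(S)$ is even. Finally, the parity of the Euler characteristic of a closed embedded surface depends only on its class in $H_2(V;\Z/2)$: it is the cube of the dual class.

(3) The element $2\xi_M-\delta(\lambda_M)$ lies in $\bar E$. The point $\zh$ has a flattening with zero boundary weight, so $\zh^{\bn}=\pm1$ when $\bn$ represents $\xi_M$. Changing the weights adds to $d$ a linear form $d':J\to\Z$ which vanishes on $E$, and every such form is realized by a change of flattening. This adds $2\pi i\,d'(\xi_M)$ to $\kappa(\lambda_M)$, and it multiplies the right side of the equation by $(-1)^{d'(\xi_M)}$. Since $\LL$ is primitive, $d'(\xi_M)$ can be any integer. \cvd

\section{The integral representation}\label{integral}

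\subsection{Poisson modes}
Every Lagrangian subspace is transverse to a coordinate Lagrangian subspace. So, after permuting labels cyclically, we may assume that
$$\LL=\{Aa\cdot x+a\cdot y\mid a\in P\},\qquad P=\{a\in\Z^n\mid Aa\in\Z^n\},$$
where $A$ is a symmetric rational matrix. Put
$$w_j=w^j_0,\qquad \alpha_j=\log w^j_0,\qquad \alpha'_j=\log w^j_1,\qquad \mathsf e=Ad_0+d_1 .$$
The right side of \eqref{twisted} is the character $\sigma(a)=(-1)^{a\cdot Aa+\mathsf e\cdot a}$ of $P$. The set of {\it modes} is
$$\Nn=\{\nu\in\R^n\mid e^{2\pi i\nu\cdot a}=\sigma(a)\ \text{ for all } a\in P\}.$$
It is a coset of $\Z^n+A\Z^n$.

Shift the variable in \eqref{gsum} by $d_0/2$ modulo $N$. By \eqref{size},
$$\Hh_N\asymp\sum_xK'(x)\prod_j\omega(e^{\alpha_j/N},e^{-\alpha'_j/N}|x_j),\qquad K'(x)=\zeta^{-d_1\cdot x/2}K(x-d_0/2).$$
For $x\in\Z^n$ write $K'(x)=e^{\pi i(x\cdot Ax-\mathsf e\cdot x)/N}\chi(x)$. Since $\zeta^{1/2}=-e^{\pi i/N}$, \eqref{quasi} becomes $\chi(x+a)=\sigma(a)\chi(x)$ for $a\in P$. Therefore
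$$\chi(x)=\sum_{\nu\in\Nn/\Z^n}\hat\chi(\nu)e^{2\pi i\nu\cdot x}.$$
Let $e_1,\ldots,e_n$ be the standard basis. The $N$-periodicity of $K'$ gives
\begin{equation}\label{period}
\hat\chi(\nu)=\hat\chi(\nu-Ae_j)\,\exp\big(2\pi iN(\nu-Ae_j)_j+\pi i(NA_{jj}-\mathsf e_j)\big).
\end{equation}
So all the $\hat\chi(\nu)$ have the same modulus, and this modulus is $\asymp1$. We normalize it to $1$.

Put $\eta_j=\pi+\frac12\im\alpha_j$, and consider the product of strips
$$Y=\{u=s+i\theta\mid s\in\R^n,\ \theta\in[0,2\pi]^n\}.$$
For $u\in Y$ set $x=(Nu-i\eta)/2\pi i$ and
$$F_\nu(u)=\hat\chi(\nu)\,e^{\pi i(x\cdot Ax-\mathsf e\cdot x)/N-\alpha'\cdot x/N+2\pi i\nu\cdot x}\prod_j\Phi_N\Big(u_j+\frac{\alpha_j+(\pi-\eta_j)i}N\Big).$$
The points $u_x=i(2\pi x+\eta)/N$ with $x\in\{0,\ldots,N-1\}^n$ are interior to $Y$. By \eqref{omegaPhi},
\begin{equation}\label{sumF}
\Hh_N\asymp\sum_x\ \sum_{\nu\in\Nn/\Z^n}F_\nu(u_x).
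\end{equation}
By \eqref{funct}, \eqref{period} and $e^{-\alpha'_j}=1-w_j$, we have
$$F_{\nu-Ae_j}(u+2\pi ie_j)=\frac{1-w_j}{1-w_je^{2\pi ix_j}}\,F_\nu(u).$$
Also $F_{\nu+e_j}=e^{2\pi ix_j}F_\nu$. Hence
\begin{equation}\label{threeterm}
(1-w_j)F_\nu(u)=F_{\nu-Ae_j}(u+2\pi ie_j)-w_jF_{\nu-Ae_j+e_j}(u+2\pi ie_j).
\end{equation}
The coefficients of this relation depend neither on $N$ nor on $\nu$.

Define the potential and the {\it level}
$$S_\nu(u)=\sum_j\Li(e^{u_j})+\tfrac12u\cdot Au+2\pi i\nu\cdot u,\qquad f_\nu=\im S_\nu .$$
By Lemma \ref{estimate},
\begin{equation}\label{asF}
F_\nu=\hat\chi(\nu)e^{-i\nu\cdot\eta}\,g_N\,\exp\Big(\frac N{2\pi i}S_\nu\Big),\qquad \log|g_N(u)|=O(\log N+|u|).
\end{equation}
Here $g_N$ does not depend on $\nu$. In the interior of $Y$ it converges locally uniformly to a nowhere vanishing function.

Write $z^j_0=e^{u_j}$. Direct differentiation gives
\begin{equation}\label{derivatives}
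\frac{\partial f_\nu}{\partial\theta_j}=-\log|1-e^{u_j}|+(As)_j,\qquad f_\nu=\Vol(z)+s\cdot\partial_sf_\nu ,
\end{equation}
and, for $a\in P$,
\begin{equation}\label{crit}
\exp(a\cdot\partial_uS_\nu)=\sigma(a)\,z_0^{Aa}z_1^a .
\end{equation}
The jump of $\Li$ across its cut gives, when $\theta_j=0$,
\begin{equation}\label{jump}
\begin{aligned}
f_{\nu-Ae_j}(u+2\pi ie_j)&=f_\nu(u)-2\pi\max(s_j,0),\\
f_{\nu-Ae_j+e_j}(u+2\pi ie_j)&=f_\nu(u)-2\pi\max(-s_j,0).
\end{aligned}
\end{equation}

\subsection{A chain complex}
We call $\{\theta_j=0\}$ a {\it bottom bank} of $Y$, and $\{\theta_j=2\pi\}$ a {\it top bank}. Consider the polyhedral chains on $Y\times\Nn$ with complex coefficients, as usual up to subdivision. They are generated by symbols $[\tau,\nu]$, with $\tau\subset Y$ an oriented compact polyhedron. Let $\Cc$ be their quotient by the relations
\begin{equation}\label{relation}
(1-w_j)[\tau,\nu]=[\tau+2\pi ie_j,\nu-Ae_j]-w_j[\tau+2\pi ie_j,\nu-Ae_j+e_j],\qquad \tau\subset\{\theta_j=0\}.
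\end{equation}
The rewriting rules \eqref{relation} for different $j$ commute. So every chain has a unique {\it normal form}, with no cell contained in a bottom bank.

The {\it level} of a chain is the maximum of the functions $f_\nu$ on the cells of its normal form. By \eqref{jump}, neither rewriting nor the boundary operator increases the level.

For $n$-chains put $\int[\tau,\nu]=\int_\tau F_\nu\,du_1\cdots du_n$. This is well defined by \eqref{threeterm}, and it vanishes on boundaries by Cauchy's theorem. By \eqref{asF}, a fixed chain of level less than $t$ has integral $O(e^{Nt/2\pi})$.

Finally, project the component of mode $\nu$ of an $n$-chain to the cube $[0,2\pi]^n$ by the map $\theta$. We get an $n$-chain in the cube, that is, a piecewise constant function $\deg_\nu$. It vanishes for boundaries and for cells contained in a bank.

\subsection{The cycle of the state sum}

\begin{prop}\label{cycle}
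Fix $\nu_0\in\Nn$. There is an $n$-chain $\Gamma\in\Cc$, independent of $N$, such that $\partial\Gamma$ has negative level, $\deg_{\nu_0}\Gamma=1$, and
$$\Hh_N\asymp\int\Gamma+O(e^{-N}).$$
\end{prop}

\Dim Let $\Box=i[0,2\pi]^n$. The infinite sum $\sum_\nu[\Box,\nu]$ is a cycle, since each top face has coefficient $\pm(1-\frac1{1-w_j}+\frac{w_j}{1-w_j})=0$ in its boundary. We move its term of mode $\nu$ to $s=-\nu$ and fill the gaps which open along the banks.

Let $\mathcal K\subset\Cc$ be the subcomplex spanned by the faces of the cubes $[\Box,\nu]$. It has a basis of cells in normal form. Let $\mathcal V$ be the complex of affine simplices in $\R^n$. For a basis element $\mathsf c$ of mode $\nu$, define by induction on the dimension
$$H(\mathsf c)=(-\nu)\otimes\mathsf c+(-\nu)*H(\partial\mathsf c)\ \in\ \mathcal V\otimes\mathcal K ,$$
where $(-\nu)*$ is the cone with vertex $-\nu$ in the first factor. As in the acyclic carrier theorem, $H$ is a chain map which lifts the identity of $\mathcal K$. For $t>0$, map $\mathcal V\otimes\mathcal K$ to $\Cc$ by $\tau\otimes[\Box',\nu]\mapsto[t\tau+\Box',\nu]$. This is a chain map because \eqref{relation} does not involve $s$.

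Let $\Gamma_t$ be the image of $\sum_\nu H[\Box,\nu]$. It is a locally finite cycle. The construction commutes with translations of the modes, so
\begin{equation}\label{Gammat}
\Gamma_t=\sum_{\nu\in\Nn}\Big([-t\nu+\Box,\nu]+\sum_ra_r[-t\nu+t\tau_r+\Box_r,\ \nu+\mu_r]\Big).
\end{equation}
Here $r$ runs over a finite set, the data $a_r,\tau_r,\Box_r,\mu_r$ do not depend on $\nu$, and each $\Box_r$ lies in a top bank. The term indexed by $\nu$ has level $-2\pi t|\nu|^2+O(1+|\nu|)$. So $\int\Gamma_t$ converges absolutely. It does not depend on $t$, by Cauchy's theorem on the chain swept out as $t$ varies.

Let $t\to0$ with $N$ fixed. Group the modes into classes $\nu_*+k$ with $k\in\Z^n$, and use $F_{\nu_*+k}(u)=F_{\nu_*}(u)e^{k\cdot(Nu-i\eta)}$. For each of the finitely many types of cells in \eqref{Gammat}, the sum over $k$ of the integrands has the form
$$\sum_{k\in\Z^n}\varphi_t(\sqrt t\,k)\,e^{ik\cdot(N\theta-\eta)} .$$
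By Lemma \ref{estimate}, $F_{\nu_*}$ is holomorphic and of exponential growth on a slightly wider product of strips. Hence $\varphi_t(y)$ tends to $F_{\nu_*}(i\theta)e^{-N|y|^2}$ in the Schwartz space, uniformly on the cell. By the Poisson formula, the sum is an approximate identity concentrated where $N\theta-\eta\in2\pi\Z^n$, that is, at the points $u_x$. It tends to $0$ uniformly on the banks. Therefore
$$\int\Gamma_1=\Big(\frac{2\pi i}N\Big)^n\sum_x\sum_{\nu\in\Nn/\Z^n}F_\nu(u_x).$$
Let $\Gamma$ be the part of $\Gamma_1$ indexed by the $\nu$ in a large ball. By \eqref{asF} the remaining terms have integral $O(e^{-N})$. They have negative level, and so does $\partial\Gamma$. We conclude by \eqref{sumF}. \cvd

\section{Deformation of the cycle}\label{morse}

\subsection{Critical points}
A {\it puncture} is a point of $Y$ with $u_j\in\{0,2\pi i\}$ for some $j$. Remove the punctures from $Y\times\Nn$. For $\theta_j=0$, glue $(u,\nu)$ to the point of the top bank which has the same level in \eqref{jump}. This is $(u+2\pi ie_j,\nu-Ae_j)$ if $s_j<0$, and $(u+2\pi ie_j,\nu-Ae_j+e_j)$ if $s_j>0$. The result is a complex manifold $X$ with affine coordinates $u$. Up to real constants, the $S_\nu$ are analytic continuations of one another across the banks. So the $f_\nu$ define a smooth function $f$ on $X$.

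Keep in \eqref{relation} only the term corresponding to this gluing. This defines a rank one local system on $X$. Through normal forms, the polyhedral chains of $X$ with these coefficients are the chains of $\Cc$ which avoid the punctures. The two boundary operators differ by the terms we dropped. By \eqref{jump}, these are lower in level by $2\pi|s_j|$.

For $R>0$ let $X_R$ and $\Cc_R$ be the parts of $X$ and $\Cc$ where all $|s_j|\leq R$. A tangent vector to $X_R$ is {\it admissible} if it does not point outwards. A point of $X_R$ is {\it critical} if $f$ has nonnegative derivative along every admissible vector. At such a point $\partial_\theta f=0$ and $s\cdot\partial_sf=-R\sum_j|\partial_{s_j}f|$. By \eqref{derivatives}, a critical point with $f\geq0$ satisfies
\begin{equation}\label{KKT}
\Vol(z)\geq f,\qquad \sum_j|\partial_{u_j}S_\nu|\leq nv_3/R .
\end{equation}
By \eqref{crit}, it solves the twisted gluing equations up to $O(1/R)$.

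Suppose that $T$ is geometric and that $\zh$ satisfies \eqref{twisted}. Write $\zh=e^{u^0}$, with $u^0=s^0+i\theta^0$ and $\theta^0\in(0,\pi)^n$. By \eqref{crit} there is a unique $\nu_0\in\Nn$ with $\partial_uS_{\nu_0}(u^0)=0$. Call $(u^0,\nu_0)$ the {\it geometric point}. Its level is $\Vol(M)$.

The Hessian of $S_{\nu_0}$ is $A+{\rm diag}(z^j_1-1)$. Its imaginary part is positive definite for $\theta\in(0,\pi)^n$. Hence $f_{\nu_0}$ is strictly convex in $s$ and strictly concave in $\theta$ on that region. This has three consequences.
\begin{itemize}
\item The geometric point is a nondegenerate critical point of index $n$, and $\zh$ is an isolated solution of \eqref{twisted}.
\item We have $f_{\nu_0}\geq\Vol(M)$ on the whole plane $\{\theta=\theta^0\}$.
\item On a small cube $\Box_0\subset\{s=s^0\}$ centered at $u^0$, $f_{\nu_0}$ has a unique maximum, at $u^0$, and it is nondegenerate.
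\end{itemize}
Put $\Gamma_0=[\Box_0,\nu_0]$. By \eqref{asF} and Laplace's method,
\begin{equation}\label{laplace}
\int\Gamma_0\asymp e^{N\Vol(M)/2\pi}.
\end{equation}

\subsection{The deformation lemma}

\begin{lem}\label{deformation}
Let $t>0$. Suppose that $X_R$ has either no critical point of level $t$, or only the geometric point, lying in its interior. Then there is $\varepsilon>0$ with the following property. Every $n$-chain $\Gamma\in\Cc_R$ of level less than $t+\varepsilon$, whose boundary has negative level, can be written in $\Cc_R$ as
$$\Gamma=c_0\Gamma_0+\Gamma'+\partial B,\qquad c_0\in\C,$$
with $\Gamma'$ of level less than $t-\varepsilon$. In the first case the term $c_0\Gamma_0$ is absent.
\end{lem}

\Dim Let $\varrho_j$ be the distance from $u_j$ to $2\pi i\Z$ in the sup norm, and let $\varrho=\min_j\varrho_j$. By \eqref{derivatives} there is a small $r>0$ such that $\partial f_\nu/\partial\theta_j\geq1$ wherever $\varrho_j\leq4r$ and all $|s_k|\leq R$. This $r$ does not depend on $\nu$. We take $\varepsilon$ much smaller than $r$ and $t$.
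\smallskip

{\it Step 1: near the punctures.} Here we decrease $\theta_j$. This crosses the banks in the direction in which \eqref{relation} can be used for rewriting. Define $[\tau,\nu]$ by \eqref{relation} also when $\tau$ lies in $-r\leq\theta_j\leq0$; this is compatible with boundaries. Consider the piecewise linear homotopy
$$u\mapsto u-i\min\big(\tau',\max(3r-\varrho_j,0)\big)\,e_j,\qquad 0\leq\tau'\leq r .$$
It does not depend on the mode, and it commutes with the translations $2\pi ie_k$. So it induces a chain homotopy on $\Cc_R$.

Along the motion the level falls at rate at least $1$. By \eqref{jump} this remains true on both branches after a bank is crossed. A point which ends in $\{\varrho_j\leq r\}$ has moved by $r$. Apply the homotopies for $j=1,\ldots,n$ in turn. Modulo boundaries and chains of negative level, $\Gamma$ becomes a chain of level less than $t+\varepsilon$, on which $f_\nu<t+\varepsilon-r$ over $\{\varrho\leq r\}$.

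Subdivide finely, and discard the cells of level less than $t-\varepsilon$. We are left with a chain $\Gamma_1$ supported in $\{\varrho>r\}$, whose boundary has level less than $t-\varepsilon$.
\smallskip

{\it Step 2: away from the punctures.} Let $U=X_R\cap\{\varrho>r/2,\ f<t+\varepsilon\}$ and $U'=U\cap\{f<t-\varepsilon\}$. On a bank in $U$ we have $|s_j|>r/2$. So for chains in $U$, the boundary operators of $\Cc$ and of $X$ agree modulo chains of level less than $t-\varepsilon$. In particular $\Gamma_1$ is a relative cycle of $(U,U')$ with local coefficients. It suffices to show that its class is zero, or a multiple of the class of $\Gamma_0$. We may use singular homology for this, since $U$ and $U'$ are open in a piecewise linear manifold.

Suppose first that $t$ is not a critical value. We claim that there are $\varepsilon_0,c>0$ with the following property. At each point of $X_R\cap\{\varrho\geq r/2,\ |f-t|\leq\varepsilon_0\}$, some admissible vector of norm at most $1$ gives $f$ a derivative less than $-c$. For finitely many modes this follows by compactness. For large $|\nu|$, note that $\nu\cdot s$ is bounded on this set. So the vector with components $-R\,{\rm sign}(\nu_j)-s_j$ in the $s$ directions is admissible and bounded, and gives the derivative $-2\pi R\sum_j|\nu_j|+O(1)$. This proves the claim.

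A partition of unity gives an admissible vector field with the same bounds. We cut it off below the level $t-\varepsilon_0/2$. Take $\varepsilon<\min(\varepsilon_0/2,cr/4)$. Then its flow for the time $2\varepsilon/c$ keeps $\Gamma_1$ in $U$ and pushes it into $U'$.

In the second case, use the same construction outside a small Morse chart around the geometric point, and a gradient field inside the chart. As in classical Morse theory, for small $\varepsilon$ the flow pushes $\Gamma_1$ into the union of $U'$ and one $n$-handle. The relative homology of this handle is generated by $\Gamma_0$. \cvd

\subsection{The growth rate}
Let $v^*$ be the supremum of $0$ and of the limits of $\Vol$ along sequences in $\C_*^n$ which satisfy \eqref{twisted} asymptotically.

\begin{prop}\label{upper}
For any ideal triangulation, $\limsup\frac{2\pi}N\log|\Hh_N|\leq v^*$.
\end{prop}

\Dim Let $\Gamma$ be as in Proposition \ref{cycle}, and let $t>v^*$. Take $R$ so large that $\Gamma\in\Cc_R$ and, by \eqref{KKT}, that $X_R$ has no critical point of level $\geq t$. Consider the infimum of the levels of the chains $\Gamma-\partial B$, with $B\in\Cc_R$. All these chains have the same boundary and the same integral as $\Gamma$. By Lemma \ref{deformation} the infimum cannot be $\geq t$. Hence $\int\Gamma=O(e^{Nt/2\pi})$. \cvd

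\noindent{\bf Proof of Theorem \ref{main}.} Let $T$ be stable. By Lemma \ref{parity}, we must show that the growth rate is $\Vol(M)$, with polynomial error, if $\zh$ satisfies \eqref{twisted}, and that it is smaller otherwise.

By Lemma \ref{parity} (1), a sequence satisfying \eqref{twisted} asymptotically is an almost solution. By stability and volume rigidity, it converges to $\zh$ if its volumes have a limit $\geq\Vol(M)$. So if $\zh$ does not satisfy \eqref{twisted}, a diagonal argument gives $v^*<\Vol(M)$, and Proposition \ref{upper} applies.

Now assume that $\zh$ satisfies \eqref{twisted}. By \eqref{KKT} and the preceding remark, the shapes at critical points of $X_R$ of level $\geq\Vol(M)$ tend to $\zh$ as $R\to\infty$. For large $R$ these points are therefore interior, so they solve \eqref{twisted} exactly. As $\zh$ is isolated, the geometric point is the only one.

Take $\Gamma$ as in Proposition \ref{cycle}, for the mode $\nu_0$ of the geometric point. As in the last proof, the infimum of the levels of the chains $\Gamma-\partial B$ is at most $\Vol(M)$. Lemma \ref{deformation} with $t=\Vol(M)$ then gives
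$$\Gamma=c_0\Gamma_0+\Gamma'+\partial B ,$$
where $\Gamma'$ has level less than $\Vol(M)-\varepsilon$. Since $f_{\nu_0}\geq\Vol(M)$ on $\{\theta=\theta^0\}$, the component of mode $\nu_0$ of $\Gamma'$ misses that plane. Evaluating $\deg_{\nu_0}$ near $\theta^0$ gives $c_0=1$. Hence
$$\int\Gamma=\int\Gamma_0+O\big(e^{N(\Vol(M)-\varepsilon)/2\pi}\big),$$
and we conclude by \eqref{laplace} and Proposition \ref{cycle}. \cvd

\section{Stable triangulations}\label{stable}

The definition of stability, and volume rigidity, make sense for any number of cusps. The function $\DD$ is continuous on $\C\mathbb P^1$, bounded by $v_3$, and zero at $0,1,\infty$. Passing to subsequences, we may assume that the shapes of an almost solution converge in $\C\mathbb P^1$. A tetrahedron {\it degenerates} if its shapes tend to $0,1,\infty$ in some order.

\subsection{Counting degenerate tetrahedra}

\begin{lem}\label{counting}
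(1) We have $\Vol_\infty(T)\leq(n-1)v_3$.

(2) Suppose that no tetrahedron has two pairs of opposite edges which give the same unordered pair of edges of $T$. Then $\Vol_\infty(T)\leq(n-2)v_3$.

(3) Suppose that $T$ is obtained from a tiling by regular ideal octahedra by cutting each one into four tetrahedra around an axis. Then $T$ is stable.
\end{lem}

\Dim (1) is clear. For (2), suppose that a single tetrahedron degenerates, say with $z_0\to1$. Then $z_1\to\infty$ and $z_1z_2\to-1$. Each $W_e$ tends to $1$, so each edge of $T$ occurs equally often in the pairs labelled $1$ and $2$. This was excluded.

(3) If one tetrahedron of an octahedron degenerates, or has a limit shape outside the upper half plane, the octahedron has limit volume at most $3v_3<v_8$. Otherwise the four angles at the axis sum to $2\pi$. We have $\DD(z)\leq\DD(z/|z|)$ in the upper half plane, and $\DD(e^{i\theta})$ is concave on $(0,\pi)$. So the volume is at most $4\DD(i)=v_8$. Thus $\Vol_\infty(T)\leq\Vol(M)-v_8+3v_3$. \cvd

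\subsection{Dehn filling}
Let $T'$ be a geometric triangulation of a two-cusped manifold $M'$. Call a cusp {\it standard} if its neighborhood is the cone, made of two tetrahedra, over a once-punctured torus $\Sigma_0$ with three distinct edges. We identify slopes with primitive vectors of the Euclidean lattice of the cusp, scaled to covolume $1$. The three edge directions cut the plane into six sectors. Let $a_0$, $b_0$ be the edge vectors spanning one of them, and let $m$ be a slope inside this sector.

We recall the layered triangulation $T'(m)$ of the filling $M'(m)$ (see \cite{GS}). Remove the cone. Suppose that the current boundary $\Sigma_k$ has edges $a_k$, $b_k$ and $c_k=a_k-b_k$.
\begin{itemize}
\item If $m\neq a_k+b_k$, glue on $\Sigma_k$ a tetrahedron $\Delta_{k+1}$ which replaces $c_k$ by $a_k+b_k$. Let $(a_{k+1},b_{k+1})$ be the one of $(a_k,a_k+b_k)$ and $(a_k+b_k,b_k)$ whose sector contains $m$.
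\item If $m=a_k+b_k$, fold $\Sigma_k$ along $c_k$, and stop.
\end{itemize}

\begin{prop}\label{filling}
Suppose that $T'$ is stable, and that $a_0$, $b_0$ make an acute angle. Then $T'(m)$ is stable for all but finitely many slopes $m$ in their sector.
\end{prop}

\Dim {\it Step 1: $T'(m)$ is geometric.} For long $m$, the hyperbolic structure of $M'(m)$ is given by a point of $G(T')$ close to the complete one. So the tetrahedra outside the cone are positive. The logarithmic holonomy $\mathsf u$ of the filled cusp is linear on the lattice, with $\mathsf u(m)=2\pi i$. Up to a complex factor it is close to the Euclidean embedding. So $\mathsf u(a_k)$ and $\mathsf u(b_k)$ make an acute angle for all $k$, and the upward vertical direction lies between them. Naming $a_k,b_k$ in positive order, we can write
$$\mathsf u(a_k)=2(x_1+iy_1),\qquad \mathsf u(b_k)=2(-x_2+iy_2),\qquad x_1,x_2,y_1,y_2>0 .$$
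If $m=pa_k+qb_k$, then $px_1=qx_2$ and $py_1+qy_2=\pi$.

The vertices of the cusp triangulation develop to the points $e^{\mathsf u(v)}$. The $2$--$3$ move on the cone over $\Sigma_k$ creates $\Delta_{k+1}$. Its shape at $c_k$ is the product of the two shapes of the cone at $c_k$, namely
$$\Big(\frac{\sinh(-x_2+iy_2)}{\sinh(x_1+iy_1)}\Big)^2 .$$
Its argument is $2(\phi_1+\phi_2)$, where $|\phi_r|<\pi/2$ and $\tan\phi_r=\tanh x_r\cot y_r$. Let $(p,q)\neq(1,1)$.
\begin{itemize}
\item If $y_1,y_2\leq\pi/2$, then $0<\phi_1+\phi_2\leq\arctan(x_1/y_1)+\arctan(x_2/y_2)<\pi/2$.
\item If $y_1>\pi/2$, then $p=1$, $q\geq2$ and $qy_2<\pi/2$. We have $\tanh(qx_2)\leq q\tanh x_2$ and $\tan(qy_2)>q\tan y_2$. So $0<-\tan\phi_1=\tanh(qx_2)\cot(qy_2)<\tan\phi_2$.
\end{itemize}
The case $y_2>\pi/2$ is symmetric. In all cases $0<\phi_1+\phi_2<\pi/2$, so $\Delta_{k+1}$ is positive. For $(p,q)=(1,1)$ the displayed product is $1$, which is the equation of the fold.
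\smallskip

{\it Step 2: the volume of a cone.} Let $I=(I_a,I_b,I_c)$ be a triple of complex numbers with product $1$. There are shapes on the two tetrahedra of the cone over $\Sigma_k$ whose products at the edges $a_k,b_k,c_k$ are given by $I$, and they are unique up to exchange. Indeed, after exchanging $a$ and $b$ if necessary, their values at $c_k$ are the roots of
$$Z^2-(1+I_c-I_a^{-1})Z+I_c ,$$
and these roots differ from $0$ and $1$. Let $\mathsf G(I)$ be the sum of the values of $\DD$ at the two roots.

The function $\mathsf G$ extends continuously to the points $[1:I_c:I_a^{-1}]$ of the compact space $\C\mathbb P^2$. So it changes by $o(1)$ when the entries of $I$ are multiplied by $1+o(1)$, uniformly in $I$. Moreover $\mathsf G(I)=0$ if $I_c=1$, because $\DD(1/z)=-\DD(z)$.
\smallskip

{\it Step 3: from $T'(m)$ to $T'$.} Take an almost solution on $T'(m)$. For an edge $e$ of $\Sigma_k$, let $O^k_e$ be the product of the shapes at $e$ on the outer side of $\Sigma_k$. We claim that there are triples $I^k$ with product $1$ such that $O^k_eI^k_e\to1$, and such that the tetrahedra inside $\Sigma_k$ have total volume $\mathsf G(I^k)+o(1)$.

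At the fold, the edge equations say that $O_c\to1$ and $O_aO_b\to1$. We take $I=(1/O_a,O_a,1)$. Suppose that $I^{k+1}$ is given, and let $z$ be the shape of $\Delta_{k+1}$ at $c_k$ and at $a_k+b_k$. Then $zI^{k+1}_{a_k+b_k}\to1$. By Step 2 we may adjust $I^{k+1}$ so that this product equals $1$. Then $\Delta_{k+1}$ and the cone over $\Sigma_{k+1}$ close up around the edge $a_k+b_k$. The $3$--$2$ move turns them into a cone over $\Sigma_k$, and we let $I^k$ be its triple. We have $I^k_c=z$, and $\mathsf G(I^k)=\mathsf G(I^{k+1})+\DD(z)$ by the five term relation. This proves the claim.

Now put the cone with triple $I^0$ back on $\Sigma_0$. The equation of the edge running into its cusp holds automatically. We obtain an almost solution on $T'$ with the same limit volume.
\smallskip

{\it Step 4: stability.} Suppose that the almost solution on $T'(m)$ degenerates, with limit volume at least $\Vol(M'(m))$. For long $m$ this is close to $\Vol(M')$. By the stability of $T'$ and volume rigidity, the almost solution on $T'$ converges to a point $z'\in G(T')$. This point is as close as we wish to the complete one, if $m$ is long enough.

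In particular $I^0$ converges in $(\C^*)^3$. As long as $\lim I^k_c\neq1$, the tetrahedron $\Delta_{k+1}$ does not degenerate and $I^{k+1}$ converges too. So there is a first $k$ with $\lim I^k_c=1$, and it comes before the fold. Put $v=a_k+b_k\neq m$. The limit shapes outside $\Sigma_k$ solve the edge equations of $T'(v)$ exactly. Since $\mathsf G(I^k)\to0$, their volume is the limit volume of the almost solution.

At the complete point of $G(T')$ we have $I^k_c=(b_k/a_k)^{\pm2}\neq1$ for all $k$. For $|v|$ below any given bound, this persists at nearby points. So $v$ is as long as we wish, and $M'(v)$ is hyperbolic. Volume rigidity for $M'(v)$ now gives
$$\Vol(M'(m))\leq\Vol(M'(v)).$$

On the other hand, $m-v$ is a nonzero lattice vector in the closed acute sector which contains $v$. So $|m|\geq|v|+c$ for a fixed $c>0$. By \cite{NZ},
$$\Vol(M'(v))=\Vol(M')-\pi^2|v|^{-2}+O(|v|^{-4}),$$
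and likewise for $m$. Hence $\Vol(M'(m))-\Vol(M'(v))\geq c'|v|^{-3}-O(|v|^{-4})$ for a fixed $c'>0$. This is positive for long $v$, a contradiction. \cvd

\subsection{The two smallest two-cusped manifolds}
By \cite{Ag}, an orientable manifold with at least two cusps has volume at least $v_8$. Equality holds only for the Whitehead link complement and the $(-2,3,8)$-pretzel link complement. Each of these has an isometry exchanging its cusps: both are fillings of one cusp of the magic manifold, whose symmetries permute the cusps and preserve the slopes \cite{MP}.

\begin{lem}\label{parents}
Each of these two manifolds has a cusp with a rectangular lattice, and two stable triangulations in which this cusp is standard. In them, $\Sigma_0$ is the rectangle cut along one diagonal or the other.
\end{lem}

\Dim Take a regular ideal octahedron with poles $t,b$ and equator $1234$. Glue its faces by
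$$t12\to t43,\qquad t23\to t14,\qquad b12\to43b,\qquad b23\to14b .$$
The edge classes are $\{t1,t2,t3,t4\}$, $\{b1,43,12,3b\}$ and $\{b2,14,23,4b\}$, each of degree $4$. We get an oriented hyperbolic manifold of volume $v_8$ with two cusps. The cusp $t$ is a square torus. Cut the octahedron around the axis $13$ or $24$. In both cases the cusp $t$ is standard, and the triangulation is stable by Lemma \ref{counting} (3).

Next, in the upper half space put $p_k=ki$ and $q_k=1+ki$ for $k=0,1,2$. The pyramids with apex $\infty$ over the squares $p_0q_0q_1p_1$ and $p_1q_1q_2p_2$ are halves of a regular octahedron. Glue the sides of their union by the translations $1$ and $2i$, and glue the two bases by $p_0q_0q_1p_1\to p_1p_2q_2q_1$. The sides of the two squares form a single edge $g$, of total angle $2\pi$. We get an oriented hyperbolic manifold of volume $v_8$ with two cusps. The cusp $\infty$ has the lattice $\Z+2i\Z$. So this manifold differs from the first one, and we have obtained both manifolds of the statement.

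Recut the union of the pyramids into the pyramid over the rectangle $p_0q_0q_2p_2$, and the prism spanned by the six points $p_k,q_k$. Cut the prism into the tetrahedra $p_0p_1p_2q_2$, $p_0p_1q_1q_2$, $p_0q_0q_1q_2$, and cut the pyramid along $p_0q_2$. The gluing of the bases matches $p_0q_1$ with $p_1q_2$. So this is a geometric triangulation with five tetrahedra, in which $\infty$ is standard.

Besides $g$, its edges are $r=p_0p_2$, $d=p_0q_2$, $e=p_0q_1$ and the vertical edge $c$. In the three tetrahedra of the prism, the pairs of opposite edges are $(gg,gd,re)$, $(gg,gd,ee)$ and $(gg,gd,re)$. In the other two they are $(cg,cr,cd)$. By Lemma \ref{counting} (2), $\Vol_\infty\leq3v_3<v_8$. Exchanging the letters $p$ and $q$ in the subdivision gives the other diagonal, with the same list of pairs. \cvd

\noindent{\bf Proof of Theorem \ref{families}.} Cases (1) and (2) follow from Lemma \ref{counting}. For (3), consider the two triangulations of Lemma \ref{parents}. Every slope other than the sides and diagonals of the rectangle lies inside an acute sector for one of them. So Proposition \ref{filling} applies.

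For the last claim, take an infinite sequence of distinct cusped manifolds of volume less than $v_8$. By the J\o rgensen--Thurston theorem, a subsequence consists of Dehn fillings, along slopes tending to infinity, of one manifold with at least two cusps and volume at most $v_8$. By \cite{Ag} it is one of the two manifolds above, so case (3) applies to almost all terms of the subsequence. \cvd

\noindent{\bf Proof of Corollary \ref{examples}.} The figure-eight sister is made of two regular tetrahedra. The complement of $5_2$ has a geometric triangulation with three tetrahedra, and volume $2.82\ldots>2v_3$ (see \cite[Section 9]{BB2}). The twist knot complements are fillings of the Whitehead link complement. None of these manifolds has $2$-torsion in $H_1$, so every closed surface in them is orientable. They all have $d_M=1$. This proves (1).

The $p/q$-filling of the Whitehead link complement is the complement of a null-homologous knot in the lens space $L(p,q)$. If $p\equiv2$ mod $4$, the generator of $H^1(L(p,q);\Z/2)$ has nonzero cube. So a dual surface has odd Euler characteristic. It meets the knot an even number of times. Tubing along the knot removes these intersections and preserves the parity of the Euler characteristic. Now (2) follows from Theorems \ref{main} (2) and \ref{families} (3). \cvd

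\end{document}
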